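\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}\newcommand{\OO}{\mathcal O}\newcommand{\PP}{\mathbb P}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\Nm}{N}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\Cl}{Cl}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Kodaira dimension of Hilbert modular varieties]{The Kodaira dimension of Hilbert modular varieties of dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

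\begin{abstract}
We determine the Kodaira dimension of every Hilbert modular variety of dimension at least $4$, for all genera and all levels. They are of general type with exactly one exception: the fourfold of level $1$ and principal genus for $\Q(\cos 2\pi/15)$, which has Kodaira dimension $3$. The proof combines an estimate for the defects that is uniform in the field with a study of the linear relations among the conditions imposed by a cusp.
\end{abstract}
\maketitle

\section{Introduction}
Our subject is the question of which Hilbert modular varieties are of general type. Let $K$ be a totally real field of degree $d$, with maximal order $\OO$, discriminant $D$, regulator $R$, class number $h$ and narrow class number $h^+$. Let $U$ be its unit group. A subscript $+$ selects the totally positive elements of a set.

For a fractional ideal $A$, the group $\Gamma_A=\PSL(\OO\oplus A)$ acts on the product $\HH^d$ of upper half-planes. We write $H_{K;A}$ for a smooth projective model of the quotient. It depends only on the \emph{genus} of $A$, that is, its class in $\Cl^+/2\Cl^+$. The number of genera is denoted $g$, and for the principal genus we write $H_K$.

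\subsection{Previous results}
Hilbert modular surfaces were classified by Hirzebruch, Van de Ven and Zagier; see \cite[Chapter VII]{vdg}. Tsuyumine \cite{ts} proved that $H_K$ is of general type if $d\ge7$, and for all but finitely many fields in each smaller degree. Logan \cite{logan} extended his criterion to all genera.

For threefolds, Kn\"oller \cite{kn}, Grundman \cite{gr} and Logan \cite{logan} proved many cases of small discriminant to be of general type. On the other hand, Elkies and Harris showed that the first two cubic fields give unirational threefolds (unpublished; see \cite[\S8]{logan}). For fourfolds, Grundman and Lippincott \cite{gl} computed arithmetic genera. We know of no earlier classification in any of the degrees $4,5,6$.

\subsection{Summary of results}
\begin{thm}\label{main}
Let $d\ge4$ and let $\Gamma$ be a subgroup of finite index of $\Gamma_A$. Then $\Gamma\backslash\HH^d$ is of general type, unless $K=\Q(\cos2\pi/15)$, the genus of $A$ is principal, and $\Gamma=\Gamma_A$. In that case its Kodaira dimension is $3$.
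\end{thm}

Thus Tsuyumine's bound $7$ can be replaced by $5$, and $5$ is optimal. No Hilbert modular variety of dimension at least $4$ is uniruled, and the exceptional one is birational to an elliptic fourfold.

\subsection{Method}
A modular form $f$ of weight $2n$ gives a pluricanonical form $f\cdot(d\tau_1\cdots d\tau_d)^{\otimes n}$ when it satisfies certain linear conditions at the cusps and elliptic points. The proofs of general type in \cite{kn,ts,gr,logan} show that there are more forms than conditions. In Sections \ref{defects} and \ref{most} we sharpen this comparison until only three varieties remain, those of principal genus with $D=725$, $1125$, $2000$.

For these three the comparison fails. However, the conditions are dependent, because modular forms are forced to vanish along certain curves and surfaces through the cusp. Section \ref{leading} describes this vanishing. In Section \ref{three} we use it to prove general type for $D=725$ and $2000$. For $D=1125$ we construct a fibration from four differences of theta series, and show that its fibres prevent the canonical class from being big.

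Taylor expansion along modular subvarieties is a classical device, used for example in \cite{gu,py}. The twisted modular forms of \S\ref{hecke} were studied by M\"oller and Zagier \cite{mz}.

\section{Defects}\label{defects}
\begin{notation}
Put $v=2|\zeta_K(-1)|=2(2\pi^2)^{-d}D^{3/2}\zeta_K(2)$ and $\rho=2^{d-1}hR$. The \emph{defect} of a cusp or elliptic point is the number of conditions it imposes in weight $2n$. Let $cn^d$ and $en^d$ be the leading terms of the sums of the defects over the cusps and over the elliptic points of $\Gamma_A$.
\end{notation}

The space of forms of weight $2n$ has dimension asymptotic to $vn^d$. Hence $H_{K;A}$ is of general type if $c+e<v$ \cite[\S1.3]{logan}.

\subsection{Cusps}
The translation lattices $M$ of the cusps are, up to totally positive scalars, the ideals $\mathfrak a^2A$ with $\mathfrak a$ running over $\Cl$. By \cite[Satz 2.4]{kn}, the condition at a cusp is that the Fourier coefficient at $\nu$ vanishes whenever $\tr\nu m<n$ for some $m\in M_+$. So the cusp contributes to $c$ the quantity
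\begin{equation}\label{cM}
\sqrt D\,\Nm(M)\,\operatorname{vol}\bigl(\{\nu\in\R_+^d:\tr\nu m<1\text{ for some }m\in M_+\}/U^2\bigr).
\end{equation}

On the hyperplane $\sum x_i=0$, with measure $dx=dx_1\cdots dx_{d-1}$, define
\[
p(x)=\Bigl(\frac{d}{\sum e^{x_i}}\Bigr)^d\le1,\qquad w(y)=\int\max(p(x)-y,0)\,dx .
\]
Let $\fb$ run over the integral ideals in the genus of $A$, and put $\zeta_A=\sum\Nm\fb^{-2}$.

\begin{prop}\label{cusp}
For every $t>0$,
\begin{equation}\label{c1}
c\le\frac{\sqrt D}{d^d}\Bigl(t\rho+g\sum_{\fb}\frac{w(t\Nm\fb)}{\Nm\fb}\Bigr).
\end{equation}
In particular $c\le d^{-d}\rho\sqrt D$. If $yw(y)\le\theta$ for all $y>0$, then
\begin{equation}\label{c2}
c\le 2d^{-d}\sqrt{\theta\rho gD\zeta_A}.
\end{equation}
\end{prop}

\begin{proof}
Write $\nu=r^{1/d}e^x$, so that $d\nu=dr\,dx$. Let $l(m)$ be the logarithmic vector of $m/(\Nm m)^{1/d}$. Then \eqref{cM} equals
\[
\frac{\sqrt D}{d^d}\int\max_{m\in M_+}\frac{p(x+l(m))}{\Nm(mM^{-1})}\,dx,
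\]
the integral being over the quotient of the hyperplane by $l(U^2)$, which has volume $2^{d-1}R$. Apply the inequality $\max_m p_m\le t+\sum_m\max(p_m-t,0)$ to the integrand, unfold, and sum over the cusps.

An ideal $\fb$ in the genus of $A$ has the form $mM^{-1}$ for $hg/h^+$ cusps, this being the order of the kernel of squaring $\Cl\to\Cl^+$. For each of these cusps there are $h^+/h$ classes of $m$ modulo $U^2$. No other ideals occur. This proves \eqref{c1}. The other statements follow by taking $t=1$ and by minimizing $t\rho+\theta g\zeta_A/t$.
\end{proof}

\begin{lem}\label{theta}
We may take $\theta=1.346$ if $d=5$ and $\theta=0.602$ if $d=4$. If $d=4$ then $w(1/4)<2.35$.
\end{lem}

\begin{proof}
Integrating $e^{-\tr\nu}\Nm(\nu)^{s-1}$ over $\R_+^d$ gives
\[
\int p^s\,dx=d^{ds-1}\Gamma(s)^d/\Gamma(ds).
\]
Since $p-y\le p^2/4y$, we may always take $\theta=\frac14\int p^2$. For $d=5$ this is $5^9/(4\cdot9!)<1.346$.

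For $d=4$ the multiplication formula gives
\[
\int p^s\,dx=\tfrac12(2\pi)^{3/2}\prod_{a=1/4,\,1/2,\,3/4}\frac{\Gamma(s)}{\Gamma(s+a)}.
\]
So the image of $dx$ under $-\log p$ is $\frac12(2\pi)^{3/2}$ times the convolution of the three densities $(1-e^{-r})^{a-1}/\Gamma(a)$. Bound each of them by $r^{a-1}e^{(1-a)r/2}/\Gamma(a)$. The convolution of these bounds is $r^{1/2}/\Gamma(3/2)$ times the expectation of $e^{r\xi}$, for a random variable $\xi\in[1/8,3/8]$ of mean $5/24$. By convexity,
\[
w(e^{-s})\le2^{3/2}\pi\int_0^s(e^{-r}-e^{-s})\,r^{1/2}\bigl(\tfrac23e^{r/8}+\tfrac13e^{3r/8}\bigr)\,dr .
\]
The right side is less than $2.35$ at $s=\log4$. Its product with $e^{-s}$ has maximum $0.601\ldots$, attained near $s=1.6$.
\end{proof}

\subsection{The residue}
We bound $\rho$ by means of the Hadamard product, in the manner of the discriminant bounds of Stark and Odlyzko.

\begin{lem}\label{had}
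Let $\Lambda$ be entire of order $1$, with $\Lambda(s)=\Lambda(1-s)$, positive on $[1,\infty)$, and with all zeros in $0<\Re s<1$. Then
\[
\log\bigl(\Lambda(2)/\Lambda(1)\bigr)\ge\tfrac27\,(\Lambda'/\Lambda)(4)\ge0 .
\]
\end{lem}

\begin{proof}
We have $\Lambda(s)=\Lambda(1)\prod(1+s(s-1)/z)$, where $z=s_0(1-s_0)$ and $s_0$ runs over the zeros modulo $s_0\mapsto1-s_0$. If $z=a+ib$ then $b^2\le(\Im s_0)^2\le a$. Hence
\[
\log\Bigl|1+\frac2z\Bigr|\ge\frac{2a+2}{(a+2)^2+b^2}\ge\frac2{a+4}\ge2\,\Re\frac1{z+12}>0 .
\]
Summing over $z$ gives the result.
\end{proof}

\begin{cor}\label{ratio}
With $b_4=1.376$, $b_5=1.553$, $b_6=1.754$, $C_4=5982$ and $C_5=12570$, we have $c/v\le(2\pi/d)^d$ for all $d$, and
\begin{align}
c/v&\le(2\pi/d)^d\,b_dD^{-1/7}&&(d=4,5,6),\label{r1}\\
(c/v)^2&\le C_d\,gD^{-8/7}\,\zeta_A/\zeta_K(2)&&(d=4,5).\label{r2}
\end{align}
\end{cor}

\begin{proof}
Take $\Lambda(s)=s(s-1)D^{s/2}(\pi^{-s/2}\Gamma(s/2))^d\zeta_K(s)$. Then $\Lambda(1)=\rho$ and $\Lambda(2)=2\pi^{-d}D\zeta_K(2)$. Since $-\zeta_K'/\zeta_K(4)\le-d\,\zeta'/\zeta(4)$, we have
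\[
(\Lambda'/\Lambda)(4)\ge\tfrac7{12}+\tfrac12\log D-0.42465\,d .
\]
Thus $\rho\le\Lambda(2)$ and $\rho\le b_dD^{-1/7}\Lambda(2)$. Substitute in Proposition \ref{cusp}, noting that $C_d>2\theta(4\pi^3/d^2)^db_d$.
\end{proof}

\subsection{Elliptic points}
Suppose that an element of the stabilizer $G$ of a point has rotation numbers $r_i\in(0,1)$. It imposes no condition if $\sum r_i\ge1$. Otherwise it contributes at most
\[
\frac{(1-\sum r_i)^d}{d!\,|G|\prod r_i}
\]
to $e$; see \cite[\S2]{logan}. For $d\ge4$ the second case occurs only when $d=4$ \cite[(7)]{ts}. The rotation numbers are then, in some order,
\[
\tfrac16(1,1,1,1)\ \ (\sqrt3\in K),\qquad \tfrac1{10}(1,1,3,3)\ \ (D=2000),\qquad \tfrac1{15}(1,2,4,7)\ \ (D=1125).
\]

\begin{lem}\label{ell}
Let $d=4$. If $\sqrt3\in K$ then $e/v\le11.25\,D^{-9/14}$. For $D=1125,2000,2304$ we have $e\le1/5040$, $2/135$, $1/18$ respectively.
\end{lem}

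\begin{proof}
A lift of such an element to $\mathrm{SL}(\OO\oplus A)$ generates the maximal order of a CM extension $L/K$ unramified at the finite primes. Let $h^-$, $Q$, $w_L$ be the relative class number, the unit index and the number of roots of unity of $L$.

Conjugacy classes of given trace correspond to ideals $\mathfrak A$ of $L$ with an isomorphism $\bigwedge^2\mathfrak A\cong A$, modulo $L^\times$. The signs of this isomorphism give the senses of rotation. For fixed senses the number of classes is therefore $0$ or
\[
\#\ker(\Cl_L\to\Cl_K^+)\cdot[U_+:\Nm U_L]=2h^-/Q .
\]
The stabilizers have order $w_L/2$.

For $D=1125,2000,2304$ we have $L=\Q(\zeta_{15}),\Q(\zeta_{20}),\Q(\zeta_{24})$ and $2h^-/Q=1$. Up to sign there are $4,2,1$ traces, and each class contributes $1/20160$, $1/135$, $1/18$ respectively.

Now let $\sqrt3\in K$ and let $\psi$ be the character of $L=K(i)$. The class number formula gives
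\[
e\le\frac{8h^-}{3Qw_L}=\frac{\sqrt D\,L(1,\psi)}{6\pi^4}.
\]
Apply Lemma \ref{had} to $D^{s/2}(\pi^{-(s+1)/2}\Gamma(\frac{s+1}2))^4L(s,\psi)$, whose logarithmic derivative at $4$ is at least $\frac12\log D-1.138$. This gives $L(1,\psi)\le\frac{1.385}{16}D^{5/14}\zeta_K(2)$, and the bound follows.
\end{proof}

\section{Results for all but three varieties}\label{most}
Let $g_0=\#\Cl/2\Cl$. We use the following known facts.
\begin{itemize}
\item $g\le2^{\lfloor d/2\rfloor}g_0$ \cite{af}.
\item A totally real field of degree $n$ has root discriminant greater than $60.8\exp(-8.6n^{-2/3})$ \cite{po}. By class field theory this applies to $D^{1/d}$ with $n=dg_0$.
\item The least discriminants of totally real fields of degrees $5$, $6$, $8$ are $14641$, $300125$, $282300416$ \cite{lmfdb,pmd}.
\item The totally real quartic fields with $D<3981$ are as follows \cite{bps,lmfdb}. Those with $D=725$, $1600$, $1957$, $2048$, $2225$, $2525$, $2624$, $2777$ have $h^+=1$. Those with $D=1125$, $2000$, $2304$, $3600$ have $h=1$ and $h^+=2$.
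\item Every totally real quartic field with $D<7168$ has $h^+\le2$. Those with $D<7488$ that contain $\sqrt3$ have $D=2304,3600,4752,7056$ \cite{lmfdb}.
\end{itemize}

\begin{prop}\label{bulk}
If $d\ge4$, then $H_{K;A}$ is of general type, except possibly when $d=4$, the genus is principal, and $D\in\{725,1125,2000\}$.
\end{prop}

\begin{proof}
For $d\ge5$ we have $e=0$. If $d\ge7$ then $c/v\le(2\pi/d)^d<1$. If $d=6$, use \eqref{r1}. If $d=5$ and $g_0=1$, then $g\le4$ and \eqref{r2} gives $(c/v)^2<0.88$. If $d=5$ and $g_0\ge2$, then $D>78000$ and \eqref{r1} gives $c/v<0.98$.

Let $d=4$. Table \ref{tab} shows that $c+e<v$ for all fields but seven. Its first row uses \eqref{r1} and the others use \eqref{r2}; the last column comes from Lemma \ref{ell}.

\begin{table}[h]
\caption{Bounds for quartic fields.}\label{tab}
\begin{tabular}{|l|r|r|l|l|}\hline
case&$D\ge$&$g\le$&$c/v\le$&$e/v\le$\\\hline
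$g_0\ge128$&$7\cdot10^6$&&0.89&0.001\\
$8\le g_0\le64$&450000&256&0.73&0.003\\
$g_0=4$&60000&16&0.58&0.01\\
$g_0=2$&16802&8&0.85&0.022\\
$g=4$, $\sqrt3\notin K$&7168&4&0.97&0\\
$g=4$, $\sqrt3\in K$&7488&4&0.946&0.037\\
$g\le2$, $\sqrt3\notin K$&3981&2&0.96&0\\
$g\le2$, $\sqrt3\in K$&4752&2&0.87&0.05\\
$g=1$, $\sqrt3\notin K$&2048&1&0.992&0\\\hline
\end{tabular}
\end{table}

The seven fields have $D=725,1125,1600,1957,2000,2304,3600$.

For $D=1957$ the field is defined by $x^4-4x^2-x+1$, so $2$ is inert. This raises the lower bound for $(\Lambda'/\Lambda)(4)$ by $0.184$, which multiplies the right side of \eqref{r2} by less than $0.95$. We get $(c/v)^2<0.99$.

The fields with $D=1600,2304,3600$ are $\Q(\sqrt2,\sqrt5)$, $\Q(\sqrt2,\sqrt3)$, $\Q(\sqrt3,\sqrt5)$. Factoring their zeta functions gives
\[
v=14/15,\ 2,\ 16/5,\qquad \rho<12.35,\ 21.29,\ 20.93 .
\]
For $D=1600$, \eqref{c2} gives $c<0.9<v$. For $D=3600$ it gives $c<2.5$, while $e<0.19$.

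For $D=2304$ the prime of norm $2$ is inert in $\Q(\zeta_{24})$, so it is not in the principal genus. There is no ideal of norm $3$. For the principal genus, \eqref{c1} with $t=1/4$ therefore gives
\[
c\le\tfrac3{16}\bigl(\tfrac{21.29}4+2\cdot2.35\bigr)<1.88,
\]
and $1.88+1/18<2$.

Finally, for $D=1125,2000,2304$ we have $v=8/15,4/3,2$. The nonprincipal genus has $\zeta_A\le\zeta_K(2)-1$. So \eqref{r2} gives $c/v<0.52$, $0.49$, $0.69$ respectively, while $e/v<0.03$.
\end{proof}

\section{Leading terms at the cusp}\label{leading}
\begin{notation}
Let $k=\Q(\sqrt5)$ and $\varphi=(1+\sqrt5)/2$. The three remaining fields are $K=k(\alpha)$, with
\[
\alpha^2=\gamma\alpha+1,\qquad \gamma=\varphi,\ \varphi^2,\ 2\varphi\quad\text{for } D=725,\ 1125,\ 2000 .
\]
They have $v=4/15,8/15,4/3$, and the second is $\Q(\cos2\pi/15)$. We take $\Gamma=\PSL_2(\OO)$, which has one cusp.

The elements $1,\varphi,\alpha,\alpha\varphi$ form a basis of $\OO$. Let $\ell$ be the first coordinate. The basis is orthonormal for the form $\ell(xy)$. Hence $\ell=\tr(\delta\,\cdot\,)$ for a totally positive generator $\delta$ of the inverse different, and Fourier expansions take the form
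\[
f(\tau)=\sum_{\nu\in\OO_+\cup\{0\}}a(\nu)e^{2\pi i\ell(\nu\tau)} .
\]
For $\nu=m+x\varphi+y\alpha+z\alpha\varphi$ we write the exponential as $q^mX^xY^yZ^z$. Let $T$ be the torus with coordinates $X,Y,Z$, and put $[y+z\varphi]=Y^yZ^z$.
\end{notation}

\begin{defn}
Let $\ord f$ be the least value of $\ell(\varepsilon\nu)$ with $a(\nu)\ne0$ and $\varepsilon\in U_+$. If $\ord f\ge m$, the \emph{leading term} of $f$ in order $m$ is the coefficient of $q^m$. It is a Laurent polynomial on $T$.
\end{defn}

Each class $\varepsilon\in U_+/U^2$ gives a boundary divisor $B_\varepsilon$ of a toroidal compactification, containing a copy of $T$ as an open subset. The divisor $B_1$ has local equation $q=0$. The leading term along $B_\varepsilon$ is that of $f(\varepsilon\tau)$.

\subsection{Polytopes}
\begin{lem}\label{poly}
There is a polytope $F$ in the hyperplane $\ell=1$ such that leading terms in order $m$ are supported on $mF$. It contains a unimodular simplex, and its volume is $107/72$, $3/2$, $8/3$ for $D=725,1125,2000$. In weight $2n$ the condition at the cusp is $\ord f\ge n$.
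\end{lem}

\begin{proof}
Consider the $\nu$ with $\ell(\nu)=1\le\ell(\varepsilon\nu)$ for all $\varepsilon\in U_+$. We must show that they lie in $F$ and satisfy $\ell(\beta\nu)\ge1$ for all $\beta\in\OO_+$.

For $D=1125$ put $\eta=1+\alpha$ and $\xi=1+\varphi\alpha$. For $D=2000$ put $\eta=1+\varphi^2\alpha$ and $\xi=1+\varphi^{-1}\alpha$. These are totally positive units with $\eta+\xi=1+\alpha^2$ and $\eta\xi=\varphi^2\alpha^2$. They are not squares, since $\ell(x^2)=1$ only when $\pm x$ is a basis vector. Thus $U_+=U^2\cup\eta U^2$.

Let $P$ be the parallelogram with vertices $1,\eta,\alpha^2,\xi$, and let $F$ be the convex hull of $P$ and $\varphi^2P$. It has the stated volume. It contains the unimodular simplex with vertices $1,\varphi^2,\eta,1+\varphi\alpha$. Its facets are $P$, $\varphi^2P$, the triangles
\[
\{1,\eta,\varphi^2\},\quad\{\eta,\varphi^2,\varphi^2\eta\},\quad\{\xi,\varphi^2\xi,\varphi^2\alpha^2\},\quad\{\xi,\alpha^2,\varphi^2\alpha^2\},
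\]
and the four triangles obtained by exchanging $\eta$ and $\xi$. Multiplication by $\xi$ takes the first triangle to the third, and multiplication by $\xi\varphi^{-2}$ takes the second to the fourth. So every facet is carried into $F$ by some $\varepsilon\in U_+\setminus\{1\}$.

The vertices of $F$ lie in $\OO_+$, so $\ell(\beta\nu)\ge1$ on $F$ for all $\beta\in\OO_+$. It follows that the facet just considered is defined by the inequality $\ell(\varepsilon\nu)\ge1$. This proves both assertions.

For $D=725$ define $F$ by the sixteen inequalities $\ell(\varepsilon^{\pm2}\nu)\ge1$, with $\varepsilon$ equal to $\varphi$, $\alpha$, $\alpha\varphi$, $\alpha/\varphi$, or the quotient of $1+\alpha$ by a basis vector. They read
\[
0\le x\le1,\qquad0\le z\le1+x,\qquad x-y_+(x,1+x-z)\le y\le y_+(x,z),
\]
where
\[
y_+=\min\Bigl\{1-x+z,\ 2+4x-2z,\ \tfrac{1+z}2,\ \tfrac{2+3x-z}2,\ \tfrac{3-2x+3z}5,\ \tfrac{2+z}3\Bigr\}.
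\]
The integral of $y_+$ over the trapezoid is $167/144$, so the volume is $107/72$. The vertices $(x,y,z)$ are
\begin{gather*}
(1,0,0),\ (0,0,1),\ (0,\tfrac12,0),\ (1,\tfrac12,\tfrac12),\ (\tfrac12,1,\tfrac32),\ (\tfrac12,1,1),\ (\tfrac23,\tfrac13,0),\\
(1,\tfrac43,2),\ (0,\tfrac23,\tfrac23),\ (\tfrac13,1,1),\ (\tfrac14,\tfrac12,0),\ (1,\tfrac54,\tfrac74),\ (\tfrac34,\tfrac54,\tfrac74),\ (0,\tfrac34,\tfrac12)
\end{gather*}
and their conjugates $(x,x-y,1+x-z)$ over $k$. They are totally positive. Their norms are $1$, $11/16$, $49/81$, $149/256$ when the denominator is $1,2,3,4$ respectively.

There are no ideals of norm $2$, $3$ or $4$. So for a vertex $\nu$ and a nonunit $\beta\in\OO_+$,
\[
\ell(\beta\nu)\ge4\bigl(\Nm(\beta\nu)/725\bigr)^{1/4}\ge(5\cdot149/725)^{1/4}>1 .
\]
Finally, $1,\varphi^2,\alpha^2,\alpha^2\varphi^2$ span a unimodular simplex in $F$.
\end{proof}

\subsection{Hecke curves}\label{hecke}
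Let $r\in\{3,5,30\}$ and suppose that $\omega\in K$ is a conjugate of the unit $4\cos^2(\pi/r)$. Write its embeddings as $4\cos^2(\pi a_i/r)$ with $0<a_i<r/2$, numbered so that $a_1=1$. Put $d_i=\frac12-\frac{a_i}r$.

The maps $\tau\mapsto\tau+1$ and $\tau\mapsto-1/(\omega\tau)$ generate the Hecke triangle group of signature $(2,r,\infty)$. By \cite{cw} this group has an equivariant holomorphic map $(h_1,\dots,h_4):\HH\to\HH^4$ with $h_1$ the identity. Here $h_i$ extends by reflection the conformal map onto the triangle with angles $\pi/2,\pi a_i/r,0$, whose area is $\pi d_i$.

We call the image in $\Gamma\backslash\HH^4$ a \emph{Hecke curve}. For $r=3$ it is the diagonal. The differences $h_i(\tau)-\tau$ have limits at $i\infty$, so a Hecke curve meets $B_1$ transversally at a point of $T$. The functions $t_i=\tau_i-h_i(\tau_1)$, $i=2,3,4$, are normal coordinates along it.

\begin{lem}\label{val}
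Let $f$ have weight $2n$ and $\ord f\ge m$. Every monomial $t^j$ in its expansion along a Hecke curve satisfies
\[
\sum_{i\ge2}d_ij_i\ge m-n\sum_{i\ge1}d_i .
\]
In particular, $f$ vanishes to order at least $6m-4n$ along the diagonal, and so does its leading term at the identity of $T$.
\end{lem}

\begin{proof}
If $\omega$ is not a square, split $f$ into eigenforms for $f(\tau)\mapsto f(\omega\tau)$. We may also assume that $t^j$ is minimal under divisibility among the monomials that occur.

An element of the Hecke group, normalized to have determinant $1$, divides $t_i$ by $(c\tau_i+d)(ch_i(\tau_1)+d)$, where $c,d$ are taken in the $i$th embedding. So the coefficient of $t^j$ transforms, up to sign, with the factor $\prod(ch_i+d)^{2n+2j_i}$, where $j_1=0$. Integrating the curvature of $\prod(\Im h_i)^{2n+2j_i}$ over a fundamental domain shows that it has $\sum(n+j_i)d_i$ zeros. At least $m$ of these are at the cusp.
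\end{proof}

\subsection{The surface for $\Q(\sqrt5)$}
Renumber the embeddings so that the first two agree on $k$. The locus $\tilde S=\{\tau_1=\tau_2,\ \tau_3=\tau_4\}$ covers the Hilbert modular surface $S$ of $k$. It meets $T$ in the curve $C=\{Y=Z=1\}$.

We take normal coordinates $u_1,u_2$ proportional to $\tau_1-\tau_2$ and $\tau_3-\tau_4$. We scale them so that $[s]=\exp(su_1+s'u_2)$, where $s'$ is the conjugate of $s\in\OO_k$.

The cusp of $S$ is resolved by one nodal curve, the closure of $C$, of self-intersection $-1$. Write $(w_1,w_2;m)$ for the class of forms of weight $(w_1,w_2)$ vanishing to order $m$ on this curve. Since $\zeta_k(-1)=1/30$, we have \cite{vdg}
\[
(w_1,w_2;m)\cdot(w_1',w_2';m')=\frac{w_1w_2'+w_2w_1'}{60}-mm' .
\]
Let $f=\sum f_ju^j$ have weight $2n$ and $\ord f\ge m$, and suppose that no proper divisor of $u^j$ occurs. As in Lemma \ref{val}, $f_j$ is a section of
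\begin{equation}\label{class}
(4n+2j_1,\ 4n+2j_2;\ m).
\end{equation}

\begin{lem}\label{surf}
The classes $\Theta=(4,8;1)$ and $\Theta'=(8,4;1)$ are nef. If $\Delta=(5,5;1)$ and $a,b\ge0$, then $a\Theta+b\Delta$ has volume $a^2/15$.
\end{lem}

\begin{proof}
The class of the diagonal is $\Delta$ \cite{gu}. Let $E$ be the Eisenstein series of weight $2$, and let $\partial$ be differentiation in the second variable. Then $2E\partial^2E-3(\partial E)^2$ is a section of $\Theta$. On the diagonal it is a nonzero cusp form of weight $12$, so it has no zeros there.

Every curve that avoids the cusp meets the diagonal, since its intersection number with $\Delta$ is positive. So every component of the divisor of our section meets the cusp curve. The total intersection number with that curve is $1$, so the divisor is irreducible. As $\Theta^2=1/15>0$, it is nef. The same holds for $\Theta'$.

The last statement is the Zariski decomposition, since $\Theta\cdot\Delta=0$ and $\Delta^2=-1/6$.
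\end{proof}

\section{Results for the three remaining varieties}\label{three}
\subsection{Discriminant $2000$}
\begin{prop}\label{2000}
If $D=2000$, then $H_K$ is of general type.
\end{prop}

\begin{proof}
Starting from all forms of weight $2n$, we require the leading terms along $B_1$ and $B_\eta$ to vanish for $m=0,\dots,n-1$ in turn. Each is supported on $mF$, which has $\frac83m^3+O(m^2)$ lattice points.

For $m\ge4n/5$, each leading term vanishes to order at least $m$ at the identity, by Lemma \ref{val}. These $\binom{m+2}3$ relations are independent, because $F$ contains a unimodular simplex. So the $n$th plurigenus is at least
\[
\Bigl(\frac43-2\cdot\frac23+2\cdot\frac{1-(4/5)^4}{24}-\frac2{135}\Bigr)n^4+O(n^3).
\]
The coefficient exceeds $0.03$.
\end{proof}

\subsection{Discriminant $725$}
Here we need the relations coming from both the diagonal and $S$. Their independence is a question of nefness.

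Let $\bar T$ be the toric variety of $F$, with polarization $H$. The closure $\bar C\cong\PP^1$ of $C$ has $H$-degree $1$. It has a neighbourhood $\PP^1\times\mathbb G_m^2$, consisting of $T$ and the open orbits for the facets $x=0$ and $x=1$.

Let $\mathfrak m$ be the ideal of the identity, and let $I$ be the ideal with support $\bar C$ generated by $(X-1)^2u_1u_2$, $u_1^4$, $u_2^4$. It contains $(Y-1,Z-1)^4$ after integral closure, so that closure is algebraic. On a resolution of $\bar T$ on which these ideals define divisors $E_{\mathfrak m}$ and $E_I$, put
\[
L_0=H-E_{\mathfrak m},\qquad L_1=H-\tfrac12E_I .
\]

\begin{lem}\label{nef}
$L_0$ and $L_1$ are nef.
\end{lem}

\begin{proof}
For $L_0$ this holds because $F$ contains a unimodular simplex.

On the formal neighbourhood of $\bar C$, the sheaf $I\otimes\OO(2H)$ is generated by $(X-1)^2u_1u_2$, $u_i^4$ and $X^2u_i^4$. So $L_1$ is nonnegative on curves lying over $\bar C$. It is also nonnegative on curves that miss $\bar C$. It remains to consider the other curves in $T$ and in the two facets.

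The polynomial $X(Y-1)(Z-1)(YZ-1)^2/Y$ is supported on $2F$ and vanishes to order $4$ along $C$, so it is a section of $2L_1$. Thus a negative curve in $T$ lies in one of the subtori $Y=1$, $YZ=1$, $Z=1$.

The lattice points of $2F$ with $x=2$ take all values $0\le z\le4$. Those with $x=0$ take all values $-3\le y-z\le1$. So on each of the first two subtori, $2L_1$ has a section equal to a monomial times $(Z-1)^4$, and there is no negative curve.

On $Z=1$ it has the section $(Y-1)^2(1-X)(1-XY)/Y$. This leaves the curves $X=Z=1$ and $XY=Z=1$. Their $H$-degrees are the widths of $F$ in $y$ and in $y-x$, both equal to $25/12$. So their $L_1$-degrees are $25/12-2>0$.

The two facets are exchanged by $\varphi^2$, which preserves the directions $u_1,u_2$. We therefore consider only $x=0$. Put
\begin{equation}\label{G0}
G_0=2+Z+Z^{-1}+ZY^{-1}+YZ^{-1}-3(Y+Y^{-1})=-10u_1u_2+O(u^4).
\end{equation}
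Then $ZG_0$ is a section of $2L_1$ on this facet, so only components of $G_0=0$ can be negative.

This curve is irreducible. Indeed, its Newton polygon is a hexagon with primitive edges, and proper Minkowski summands of the hexagon define curves that are smooth in the torus. If the curve were reducible, the two branches at the identity would thus lie on distinct components. These would be conjugate over $\Q$ and have the same Newton polygon, which is impossible with primitive edges.

The $H$-degree of the curve is the sum of the widths of the facet in $z$, $y$ and $y+z$, namely $1+\frac32+\frac53$. Each branch meets $\frac12E_I$ with multiplicity $2$. So its $L_1$-degree is $1/6>0$.
\end{proof}

\begin{prop}\label{725}
If $D=725$, then $H_K$ is of general type.
\end{prop}

\begin{proof}
Fix $n$. For $0\le m\le n$ put $\mu=6m-4n$ and $s=5m-4n$, and let
\[
Q_s=\{j\in\R_{\ge0}^2:3j_1+j_2<2s\ \text{ or }\ j_1+3j_2<2s\}.
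\]
Let $V_m$ be the space of forms of weight $2n$ with $\ord f\ge m$ and $f_j=0$ for all $j\in Q_s$. Then $V_0$ is the space of all forms. The elements of $V_n$ are pluricanonical, since the elliptic points impose no condition. We pass from $V_m$ to $V_{m+1}$ in two steps.

\emph{First we require the leading term to vanish.} It is supported on $mF$. Its expansion in the monomials $(X-1)^iu^j$ involves only those with $j\notin Q_s$ and $i+j_1+j_2\ge\mu$. Comparing Newton polyhedra, such polynomials are the sections of
\[
mH\quad(\mu\le0),\qquad -sH+\mu L_0\quad(s\le0\le\mu),\qquad sL_1+4(n-m)L_0\quad(s\ge0).
\]
These divisors are nef by Lemma \ref{nef}. So up to $O(n^2)$ the number of sections is the Euler characteristic, which is obtained from $\frac{107}{72}m^3$ by subtracting the number of conditions.

For $\mu\ge0$, each $j\in Q_s$ accounts for $m+1$ conditions, and each other $j$ for $\max(\mu-j_1-j_2,0)$. Since $2s\le\mu$ and $\mu-m=s$, the total is
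\[
\frac{\mu^3}6+\int_{Q_s}(j_1+j_2-s)\,dj+O(n^2).
\]
The integral vanishes: for $s>0$, the region $Q_s$ is the union of the triangle with vertices $(0,0)$, $(2s,0)$, $(s/2,s/2)$ and its mirror image. Summing over $m$, the first steps lower the dimension by at most $(\frac{107}{288}-\frac19)n^4+O(n^3)$.

\emph{Next we require $f_j=0$ for $j\in Q_{s+5}\setminus Q_s$,} in order of increasing $j_1+j_2$. Suppose that $j_1\le j_2$. Then $3j_1+j_2=2s+O(1)$. Up to a bounded error, the class \eqref{class} is therefore $a\Theta+(m-a)\Delta$ with $a=(j_2-j_1)/2$. By Lemma \ref{surf} it has at most $(j_1-j_2)^2/120+O(n)$ sections. The case $j_1>j_2$ is symmetric. So the second steps lower the dimension by at most
\[
\int_{Q_n}\frac{(j_1-j_2)^2}{120}\,dj+O(n^3)=\frac{n^4}{180}+O(n^3).
\]
Altogether
\[
\dim V_n\ge\Bigl(\frac4{15}-\frac{107}{288}+\frac19-\frac1{180}\Bigr)n^4+O(n^3)=\frac{n^4}{1440}+O(n^3).\qedhere
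\]
\end{proof}

\subsection{Discriminant $1125$}
For an even unimodular $\OO_k$-lattice $\Lambda$, let $\theta_\Lambda$ be the theta series of $\Lambda\otimes\OO$. It is a form for $\Gamma$ whose weight is half the rank. Let $H_4$ be the icosian lattice, of rank $4$ over $\OO_k$ \cite{ma}, and extend the scalars of $E_8$ and $D_{16}^+$ to $\OO_k$. Put
\[
\chi=\theta_{E_8}-\theta_{H_4\oplus H_4},\qquad J=\theta_{E_8\oplus E_8}-\theta_{D_{16}^+},
\]
and let $\chi'(\tau)=\chi(\eta\tau)$ and $J'(\tau)=J(\eta\tau)$. The weights are $4$ and $8$, and $J$ is a pullback of Schottky's form.

\begin{notation}
Put $a_i=[\varphi^i]+[\varphi^i]^{-1}-2$ and $G_i=a_{i-1}+a_{i+1}-3a_i$; this agrees with \eqref{G0}. We have
\[
G_i+G_{i+1}=a_ia_{i+1},\qquad a_{i-1}a_{i+2}=(a_{i+1}-a_i)^2 .
\]
With $x_1=X[\varphi^3]$, $x_2=X$ and $b=(1-x_1)(1-x_2)$, define
\begin{gather*}
y_0=ba_1,\qquad y_1=ba_2-a_0a_1,\qquad y_2=ba_0-x_1x_2a_1a_2,\\
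\bar\chi=y_1+y_2-3y_0,\qquad\bar J=(y_1-y_0)(y_2-y_0)+y_0^2 .
\end{gather*}
Thus $\bar\chi=-\bigl(G_0+(x_1+x_2)G_1+x_1x_2G_2\bigr)$. Define $b',y_i',\bar\chi',\bar J'$ by the same formulas, with $x_1=X[\varphi^2]$, $x_2=X[\varphi]$ and each $a_i$ replaced by $a_{i+1}$.
\end{notation}

\begin{lem}\label{lead}
We have $\ord\chi=2$ and $\ord J=4$. For nonzero constants $c_1,c_2$, the leading terms of $\chi,\chi',J,J'$ are
\[
c_1[\varphi^2]\bar\chi,\quad c_1[\varphi^2]\bar\chi',\quad c_2[\varphi^2]^2\bar J,\quad c_2[\varphi^2]^2\bar J' .
\]
All four forms are pluricanonical.
\end{lem}

\begin{proof}
Write a vector of $\Lambda\otimes\OO$ as $\alpha v_1+v_2$ with $v_i\in\Lambda$, and put $t_i=(v_i,v_i)/2$. Its exponent is
\[
\nu=t_1+t_2+\bigl(\gamma t_1+(v_1,v_2)\bigr)\alpha .
\]
There is no cusp form of weight $4$ over $k$, because $(4,4;1)\cdot\Theta<0$. So the two lattices of rank $8$ have the same theta series over $k$, and the terms with $v_1,v_2$ dependent cancel in $\chi$. The other terms have $\ell(\nu)\ge2$, with equality when $t_1,t_2\in\{1,\varphi^2\}$.

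Each lattice has $240$ roots. The numbers of roots having inner product $0,1,\varphi,\varphi^{-1}$ with a given root are $126,56,0,0$ in $E_8$ and $150,20,12,12$ in $H_4\oplus H_4$. Hence $t_1=t_2=1$ contributes $-2880[\varphi^2]G_0$. The other three choices of $(t_1,t_2)$ give the remaining terms of $\bar\chi$.

For $J$, expand in the basis $\alpha,\alpha\varphi,1,\varphi$. Schottky's form is a cusp form of degree $4$ that vanishes on Jacobians \cite{ig}. So $\ell(\nu)\ge4$, and the leading term comes from the lowest term of Schottky's form, which was found in \cite{bg}. Up to a nonzero constant, that term is
\begin{equation}\label{det}
\prod_{i<j}\frac{(1-q_{ij})^2}{q_{ij}}\cdot\det(c_{ij}),\qquad c_{ii}=1,\quad c_{ij}=\frac{1+q_{ij}}{1-q_{ij}} .
\end{equation}
To see this form of it, note that the lowest term has exponents $-1,0,1$ in each $q_{ij}$. It vanishes when the $q_{ij}$ are the cross-ratios of a rational curve with four nodes. For such a curve, $(c_{ij})$ is the Gram matrix of four binary quadratic forms of discriminant $1$. So these cross-ratios are dense in the irreducible hypersurface $\det(c_{ij})=0$, and comparing degrees gives \eqref{det}.

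In our situation $q_{12}=x_1$, $q_{34}=x_2$, $q_{13}=[1]$, $q_{14}=q_{23}=[\varphi]$ and $q_{24}=[\varphi^2]$. Then \eqref{det} becomes $16\bar J/x_1x_2$, and the diagonal entries contribute the factor $[\varphi^2]^2x_1x_2$.

For $\chi'$ and $J'$, replace $\alpha$ by $\alpha'=(\alpha-1)/\varphi$. Since $\eta\alpha'^2=\xi$ and $\eta\alpha'=\varphi\alpha$, the exponent becomes $t_1\xi+t_2\eta+\varphi(v_1,v_2)\alpha$. This gives the primed formulas with the same constants.

The condition at the cusp now holds by Lemma \ref{poly}. At a point of type $\frac1{15}(1,2,4,7)$, the weighted degree of an invariant monomial $n$-canonical form is a multiple of $15$ and is at least $14n$. For $n<15$ it is therefore at least $15n$, which is the required condition.
\end{proof}

Let $\Phi=(\chi:\chi':J:J')$, a rational map from $H_K$ to $\PP(1,1,2,2)$.

\begin{lem}\label{deg}
The only irreducible component of positive dimension of $\{\bar\chi=\bar\chi'=\bar J=\bar J'=0\}\subset T$ is $C$. The restrictions of $\Phi$ to $B_1$ and $B_\eta$ are dominant, of degree at least $32$.
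\end{lem}

\begin{proof}
Put $p_0=(1-Y)(1-Z)$ and $p_1=(1-YZ)(1-YZ^2)$. Expansion gives the identities
\begin{align}
\bar\chi+\bar\chi'&=-(p_0+Xp_1)^2/YZ,\label{i1}\\
\bar J+\bar J'&=5y_0y_0'-(y_1-y_2)(y_1'-y_2')+y_0'\bar\chi+y_0\bar\chi'.\label{i2}
\end{align}
Consider the locus $\bar\chi=\bar\chi'=0$. If $p_0p_1=0$ at one of its points, then $p_0=p_1=0$, so $Y=1$ and $Z=\pm1$. On the line $Y=1$, $Z=-1$ the polynomial $\bar\chi$ is not identically zero. So this part of the locus is the union of $C$ and a finite set.

Elsewhere $X=-p_0/p_1$. The functions
\[
r=1-a_2/a_1,\qquad t=a_0/(a_1-a_2)
\]
determine $(Y,Z)$ exactly up to simultaneous inversion. With this value of $X$ we have $b'-b=ta_1$ and $x_1x_2a_1a_2=(b'-b)^2$, and
\[
-a_2\bar\chi/a_1^2=(2r^2+r-2)t^2+(3r^2-4r+4)t-(r^2+3r-2).
\]
The discriminant in $t$ is $17r^4+4r^3+28r^2-64r+32$, which is squarefree. So the rest of the locus is a double cover of an open subset of an irreducible curve $E$ of genus $1$.

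On $E$ we have $b/a_1=t(r+t)/(rt-r-2)$, so the ratios of the $y_i,y_i'$ are functions on $E$. At the two points $r=0$, $t=1\pm\sqrt2$ we find that $\bar J/y_0^2=1$ and $\bar J'/\bar J=(1-2/t)^2$. Thus $\bar J$ is not identically zero, which proves the first assertion. Also $\bar J'/\bar J$ is not constant on $E$.

On $E$ we have $4\bar J=5y_0^2-(y_1-y_2)^2$, and likewise for $\bar J'$. Put
\[
\beta_\pm=\frac{\sqrt5\,y_0'\pm(y_1'-y_2')}{\sqrt5\,y_0\pm(y_1-y_2)} .
\]
Then $\bar J'/\bar J=\beta_+\beta_-$, and \eqref{i2} becomes $1+\beta_+\beta_-=2(\beta_++\beta_-)$. So
\[
\bar J'/\bar J=\beta_+(2\beta_+-1)/(\beta_+-2).
\]
Since $E$ has genus $1$, the nonconstant function $\beta_+$ has degree at least $2$. Hence $\bar J'/\bar J$ has degree at least $4$ on $E$.

For a general constant $c_0$, the equations $\bar\chi=\bar\chi'=\bar J'-c_0\bar J=0$ therefore have at least $8$ isolated solutions with $\bar J\ne0$. Each has multiplicity at least $2$, by \eqref{i1}. The degree of $\Phi|_{B_1}$ is the degree of the map $(\bar\chi/\sqrt{\bar J},\ \bar\chi'/\sqrt{\bar J},\ \bar J'/\bar J)$ from the double cover defined by $\sqrt{\bar J}$ to $\mathbb C^3$. It is thus at least $2\cdot8\cdot2=32$. The involution $\tau\mapsto\eta\tau$ gives the same result for $B_\eta$.
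\end{proof}

Let $\lambda$ be the class of forms of weight $1$. It is ample on the Baily--Borel compactification, and $(2\lambda)^4=24v=64/5$. Choose a smooth model that dominates this compactification, contains $B_1$ and $B_\eta$, and makes $\Phi$ a morphism. Let $V$ be a general fibre of $\Phi$; it is a curve. By Lemma \ref{deg},
\begin{equation}\label{BV}
(B_1+B_\eta)\cdot V\ge64 .
\end{equation}

\begin{lem}\label{lam}
$2\lambda\cdot V\le64$.
\end{lem}

\begin{proof}
Let $W$ be a general member of a very ample system $|2N\lambda|$ on the Baily--Borel compactification. It is a smooth threefold avoiding the cusp and the elliptic points. We must show that $\deg\Phi|_W\le64N$.

\emph{Step 1: forced vanishing.} Let $\sigma$ generate $\mathrm{Gal}(K/k)$. Since $\eta^\sigma/\eta=(\varphi/\eta)^2$, the $\Gamma$-translates of $\tilde S$ and $\eta\tilde S$ are fixed loci of involutions in $\Gamma\sigma$. So two of them can meet only at elliptic points. The stabilizer of $\tilde S$ is $\PSL_2(\OO_k)$, because the elements of $\OO$ negated by $\sigma$ are the multiples of the nonunit $2\alpha-\gamma$. The surface $S$ meets $B_1$ and not $B_\eta$, so $S\ne\eta S$. Hence $S$ and $\eta S$ are embedded and disjoint away from the elliptic points.

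The surface $S$ contains one Hecke curve with $r=3$ and two with $r=5$. Their degrees with respect to $2\lambda$ are $\sum d_i=2/3$ and $4/5$. We also count their images in $\eta S$ as Hecke curves.

There are four more with $r=30$, for which the $d_i$ are distinct permutations of $(14,8,4,2)/30$. They lie on neither surface, since the four $d_i$ are unequal. In this case $\omega$ is not a square, so $\Gamma$ meets the Hecke group in a subgroup of index $2$, and the degree is $28/15$. All these curves are parametrized birationally, since each parametrization meets $B_1$ or $B_\eta$ just once, transversally.

Let $f$ have weight $2n$ and $\ord f\ge n$. Intersecting \eqref{class} with $\Theta$ and $\Theta'$ shows that $f_j=0$ along $S$ and $\eta S$ for $j\in n\mathcal R$, where
\[
\mathcal R=\{j\in\R_{\ge0}^2:2j_1+j_2<\tfrac32\ \text{ or }\ j_1+2j_2<\tfrac32\}.
\]
This quadrilateral has area $3/4$, and the mean of $j_1+j_2$ on it is $5/6$. Lemma \ref{val} gives the further conditions
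\begin{gather*}
i+j_1+j_2\ge2n\quad(r=3),\qquad i+3j_1+j_2\ge2n\quad(r=5),\\
4j_2+2j_3+j_4\ge n\quad(r=30).
\end{gather*}
In the first two, $i$ is the exponent of the coordinate normal to the curve inside the surface. For the second curve with $r=5$, exchange $j_1$ and $j_2$.

\emph{Step 2: an intersection number.} On $W$ these conditions define ideal sheaves supported on two disjoint curves and finitely many points. They are locally monomial, with Newton polyhedra proportional to $n$. So there are a resolution $\tilde W\to W$ and a relatively nef $\Q$-divisor $L=2\lambda-(\text{exceptional})$ such that each $f$ as above gives a section of $nL$.

The number $L^3/6$ is the leading coefficient of the Euler characteristic of $2n\lambda$ twisted by the ideal sheaf. To compute it, start from $(2\lambda)^3\cdot W/6=\frac{32}{15}N$ and subtract the following terms, each multiplied by $N$.
\begin{itemize}
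\item For each surface, the integral over $\mathcal R$ of
\[
(4+2j_1,4+2j_2;0)\cdot(4,4;0)=(8+2j_1+2j_2)/15 .
\]
This is $29/60$.
\item For each curve with $r=3$, the degree $2/3$ times the integral of $\max(2-j_1-j_2,0)$ outside $\mathcal R$. The integral is $11/24$.
\item For each curve with $r=5$, the degree $4/5$ times the integral of $\max(2-3j_1-j_2,0)$ outside $\mathcal R$. The integral is $1/48$.
\item For each curve with $r=30$, the degree $28/15$ times the volume $1/48$ of the simplex $4j_2+2j_3+j_4<1$.
\end{itemize}
Thus
\[
\frac{L^3}{6N}=\frac{32}{15}-2\cdot\frac{29}{60}-2\cdot\frac{11}{36}-4\cdot\frac1{60}-4\cdot\frac7{180}=\frac13,
\]
and $L^3=2N$.

\emph{Step 3: $L$ is nef.} Consider the Taylor coefficients of $\chi$ and $J$ along $S$ on the inner boundary of $2\mathcal R$ and $4\mathcal R$. They are sections of classes orthogonal to $\Theta$ or $\Theta'$. Such a section is zero if it vanishes on the cusp curve. If it is nonzero, each component of its divisor meets the cusp curve, since $\Theta$ and $\Theta'$ are positive on all other curves that avoid the cusp.

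By \eqref{G0} and its analogues for $G_1,G_2$, the polynomial $\bar\chi$ has no term $u_1^3$ or $u_2^3$. So $\chi_{(3,0)}=\chi_{(0,3)}=0$. At $X=0$ we have
\[
\bar\chi=-G_0,\qquad4\bar J=G_0^2-a_{-1}a_0a_1 .
\]
So $\chi_{(1,1)}$, $J_{(6,0)}$ and $J_{(0,6)}$ are nonzero at the node of the cusp curve. Their zeros therefore form finitely many curves, each of which meets $T$.

Call these curves, their images under $\eta$, and the Hecke curves \emph{special}. At a point of $S$ on no special curve, the ideal $(\chi^2,J)$ has the same integral closure as $(u_1^6,u_1^2u_2^2,u_2^6)$. So the five sections $\chi^2,\chi\chi',\chi'^2,J,J'$ generate $4L$ above that point. In particular their common zero locus coincides with $S$ near it. The last statement also holds at a general point of $C$, after dividing by $q^4$. The same is true for $\eta S$.

Suppose that $L$ is negative on some curve. That curve is not contracted in $W$, and it lies in the base locus of the five sections. So its image is not contained in $S\cup\eta S$. The image must meet the support of the ideal sheaf, and it can do so only on a special curve.

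Since $W$ is general, it follows that the common zero locus of the four forms has a component $\Sigma\ne S,\eta S$, of dimension at least $2$, which contains a special curve. By symmetry we may assume that the closure of $\Sigma$ meets $T\subset B_1$. It then does so in positive dimension, and so it contains $C$ by Lemma \ref{deg}. But near a general point of $C$ the common zero locus is $S$. This contradiction shows that $L$ is nef.

\emph{Step 4.} The five sections embed $\PP(1,1,2,2)$ as a quadric in $\PP^4$. The volume of their moving part on $\tilde W$ is thus $2\deg\Phi|_W$. It is at most the volume of $4L$, which is $(4L)^3=128N$.
\end{proof}

\begin{prop}\label{1125}
If $D=1125$, then $H_K$ has Kodaira dimension $3$.
\end{prop}

\begin{proof}
By Lemmas \ref{lead} and \ref{deg}, the Kodaira dimension is at least $3$. Suppose that $H_K$ is of general type. Then some nonzero $n$-canonical form vanishes on both $B_1$ and $B_\eta$. It comes from a form of weight $2n$ with $\ord f\ge n+1$. So $2n\lambda-(n+1)(B_1+B_\eta)$ is effective, and it has nonnegative degree on $V$. By \eqref{BV} and Lemma \ref{lam}, that degree is at most $64n-64(n+1)<0$, a contradiction.
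\end{proof}

\section{Results at higher level}
A generically finite cover of a variety of general type is of general type. So Theorem \ref{main} follows from Propositions \ref{bulk}, \ref{2000}, \ref{725}, \ref{1125} and the next statement.

\begin{prop}
Let $D=1125$ and let $\Gamma'$ be a proper subgroup of finite index of $\Gamma=\PSL_2(\OO)$. Then $\Gamma'\backslash\HH^4$ is of general type.
\end{prop}

\begin{proof}
The inertia groups of $B_1$ and $B_\eta$ are generated by the translations by $1$ and $\eta$. Their conjugates include the translations by all elements of $U_+$, and $U_+$ spans $\OO$. Since $\Gamma$ is generated by elementary matrices \cite{va}, the two translations generate it as a normal subgroup. So one of them acts nontrivially on $\Gamma/\Gamma'$.

Hence a smooth model $H'$ of the cover is ramified over $H_K$ along a prime divisor $B'$ above $B_1$ or $B_\eta$. Thus $4K_{H'}-\Phi^*\OO(2)-4B'$ is effective. By Lemma \ref{deg}, $B'$ dominates $\PP(1,1,2,2)$. The generic fibre of $H'$ over this threefold is an irreducible curve, on which $B'$ has positive degree. Therefore $K_{H'}$ is big.
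\end{proof}

\section{Future work}
Theorem \ref{main} does not cover the larger groups $\mathrm{PGL}^+(\OO\oplus A)$ that are also considered in \cite{logan}. The ratio $c/v$ is the same for them, but there are more elliptic points with nonzero defect, and these would have to be counted.

It would also be interesting to find a Weierstrass equation for the Jacobian of the elliptic fibration on the exceptional fourfold. Our construction of the fibration does not explain its fibres in terms of abelian varieties with real multiplication.

\begin{thebibliography}{99}
\bibitem{af} J.~V. Armitage and A. Fr\"ohlich. Classnumbers and unit signatures. \emph{Mathematika} 14 (1967), 94--98.
\bibitem{bg} B. Brinkmann and L. Gerritzen. The lowest term of the Schottky modular form. \emph{Math. Ann.} 292 (1992), 329--335.
\bibitem{bps} J. Buchmann, M. Pohst and J. von Schmettow. On the computation of unit groups and class groups of totally real quartic fields. \emph{Math. Comp.} 53 (1989), 387--397.
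\bibitem{cw} P. Cohen and J. Wolfart. Modular embeddings for some non-arithmetic Fuchsian groups. \emph{Acta Arith.} 56 (1990), 93--110.
\bibitem{vdg} G. van der Geer. \emph{Hilbert modular surfaces}. Springer, 1988.
\bibitem{gr} H.~G. Grundman. On the classification of Hilbert modular threefolds. \emph{Manuscripta Math.} 72 (1991), 297--305.
\bibitem{gl} H.~G. Grundman and L.~E. Lippincott. Computing the arithmetic genus of Hilbert modular fourfolds. \emph{Math. Comp.} 75 (2006), 1553--1560.
\bibitem{gu} K.-B. Gundlach. Die Bestimmung der Funktionen zur Hilbertschen Modulgruppe des Zahlk\"orpers $\Q(\sqrt5)$. \emph{Math. Ann.} 152 (1963), 226--256.
\bibitem{ig} J. Igusa. Schottky's invariant and quadratic forms. In \emph{E.~B. Christoffel}, Birkh\"auser, 1981, 352--362.
\bibitem{kn} F.~W. Kn\"oller. Beispiele dreidimensionaler Hilbertscher Modulmannigfaltigkeiten von allgemeinem Typ. \emph{Manuscripta Math.} 37 (1982), 135--161.
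\bibitem{lmfdb} The LMFDB Collaboration. The $L$-functions and modular forms database. \texttt{www.lmfdb.org}.
\bibitem{logan} A. Logan. The Kodaira dimension of Hilbert modular threefolds, with an appendix by A. Logan and J. Voight. arXiv:2501.15719.
\bibitem{ma} H. Maass. Modulformen und quadratische Formen \"uber dem quadratischen Zahlk\"orper $R(\sqrt5)$. \emph{Math. Ann.} 118 (1941), 65--84.
\bibitem{mz} M. M\"oller and D. Zagier. Modular embeddings of Teichm\"uller curves. \emph{Compos. Math.} 152 (2016), 2269--2349.
\bibitem{pmd} M. Pohst, J. Martinet and F. Diaz y Diaz. The minimum discriminant of totally real octic fields. \emph{J. Number Theory} 36 (1990), 145--159.
\bibitem{po} G. Poitou. Minorations de discriminants (d'apr\`es A.~M. Odlyzko). \emph{S\'eminaire Bourbaki} 1975/76, expos\'e 479.
\bibitem{py} C. Poor and D.~S. Yuen. Restriction of Siegel modular forms to modular curves. \emph{Bull. Austral. Math. Soc.} 65 (2002), 239--252.
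\bibitem{ts} S. Tsuyumine. On the Kodaira dimensions of Hilbert modular varieties. \emph{Invent. Math.} 80 (1985), 269--281.
\bibitem{va} L.~N. Vaserstein. On the group $\mathrm{SL}_2$ over Dedekind rings of arithmetic type. \emph{Mat. Sb.} 89 (1972), 313--322.
\end{thebibliography}
\end{document}
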